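\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Order}{\mathcal{O}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Mon}{\mathcal{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\form}[1]{\langle #1 \rangle}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\sn}{sn}
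\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Res}{Res}

\title{Unbounded $R$-equivalence on spinor groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For tori, for the groups $\SL_{1}(A)$ and for isotropic simply connected simple groups, $R$-equivalence is generated by rational curves whose degree is bounded independently of the field. We show that there is no such bound for general semisimple groups. It fails for the spinor group of the generic quadratic form of any dimension $n \ge 21$ over rational function fields of characteristic zero. As a consequence, the $R$-trivial elements of a simply connected group need not be generated by those of its maximal tori, and $R$-equivalence does not commute with ultrapowers. The proof turns a rational curve on the group into a point of odd degree on a K3 surface in characteristic two.
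\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

\subsection{Aim of the paper}

Let $G$ be a connected reductive group over a field $F$. The elements of $G(F)$ that can be joined to the identity by a rational curve defined over $F$ form a normal subgroup $RG(F)$. The quotient is the group $G(F)/R$ of $R$-equivalence classes. The definition allows curves of any degree, but in the basic cases a bounded family of curves is enough.
\begin{itemize}
\item If $G$ is a torus, then $RG(F)$ is the image of the rational points of one quasi-trivial torus, by Colliot-Th\'el\`ene and Sansuc \cite{CTS77}.
\item If $G = \SL_{1}(A)$ for a central division algebra $A$, then $RG(F)$ is generated by the commutators of $A^{\times}$, by Voskresenski\u{\i} \cite[\S 18.2]{Vos98}. Chernousov and Merkurjev \cite{CM98} proved a unitary analogue.
\item If $G$ is simply connected, absolutely almost simple and isotropic, then $RG(F)$ is the subgroup $G(F)^{+}$ generated by unipotent radicals of parabolic subgroups, by Gille \cite[Th\'eor\`eme 7.2]{Gil09}. This is the link between $R$-equivalence and the Kneser--Tits problem; see \cite{Ces26} for recent progress.
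\end{itemize}
This raises the following boundedness problem. \emph{Is $RG(F)$ always generated by the endpoints of rational curves whose degree is bounded in terms of the type of $G$? For example, is it generated by the subgroups $RT(F)$, where $T$ runs through the maximal tori of $G$?}

Anisotropic spinor groups are the natural test case. Building on work of Rost \cite{Ros88}, Chernousov and Merkurjev \cite{CM01} expressed $\Spin(q)(F)/R$ through zero-cycles with coefficients in $K_{1}$ on the quadric of $q$. That description involves closed points of all degrees and does not decide the problem.

We show that the answer is negative, even if the field is fixed and the bound is allowed to depend on it. The closest earlier result we know of is due to Voisin \cite{Voi25}, who proved that zero-cycles on certain Fano hypersurfaces satisfy no boundedness statement of this kind. We use her method in one step. It does not apply directly to a group variety, which is geometrically rational and whose smooth compactifications have no holomorphic forms of positive degree.

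\subsection{Main results}

Let $q$ be a non-degenerate quadratic form over a field $F$ of characteristic zero. Let $G = \Spin(q)$ and let $\pi \colon G \to \SO(q)$ be the double covering. By a \emph{curve} in $G$ we mean an element $\gamma \in G(F(s))$ that is regular at $s = 0$ and $s = \infty$. We say that $\gamma$ has \emph{degree at most $d$} if $\pi(\gamma) = M/Q$, where $Q$ and the entries of the matrix $M$ are polynomials in $s$ of degree at most $d$. Let $R_{d}G(F)$ be the subgroup generated by the elements $\gamma(0)\gamma(\infty)^{-1}$ for all such $\gamma$. Then
\[
	R_{1}G(F) \subset R_{2}G(F) \subset \cdots,
	\qquad
	\bigcup_{d} R_{d}G(F) = RG(F).
\]
There is no restriction on the number of curves used to write an element of $R_{d}G(F)$.

\begin{MainThm} \label{thm: main}
Let $k_{0}$ be a field of characteristic zero, let $x_{1}, x_{2}, \dots$ be independent variables, let $n \ge 21$, and let $G = \Spin(\form{x_{1}, \dots, x_{n}})$. For every $d$ there is an integer $m_{0} \ge n$ with the following property. If $F = k_{0}(x_{1}, \dots, x_{m})$ with $m_{0} \le m \le \infty$, then there is a homomorphism
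\[
	\varepsilon \colon G(F) \to \{\pm 1\}
\]
that is trivial on $R_{d}G(F)$ and non-trivial on $RG(F)$.

In particular, for $F = k_{0}(x_{1}, x_{2}, \dots)$ we have $R_{d}G(F) \ne RG(F)$ for all $d$.
\end{MainThm}

\begin{Cor} \label{cor: consequences}
Let $G$ be as above and $F = k_{0}(x_{1}, x_{2}, \dots)$.
\begin{enumerate}
\item \label{ass: tori}
The group $RG(F)$ is not contained in the subgroup generated by the commutators of $G(F)$ and the groups $RT(F)$ for all maximal $F$-tori $T \subset G$.
\item \label{ass: ultrapower}
Let $F^{\ast}$ be an ultrapower of $F$ for a non-principal ultrafilter on the positive integers. There is a sequence in $RG(F)$ whose class in $G(F^{\ast})$ does not lie in $RG(F^{\ast})$.
\item \label{ass: no variety}
There is no morphism $Y \to G$ of $F$-schemes of finite type such that $Y(F')$ has image $RG(F')$ for all field extensions $F'/F$.
\end{enumerate}
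\end{Cor}

The proof of Theorem \ref{thm: main} passes through an auxiliary variety. For quadratic forms $\varphi_{1}, \varphi_{2}, \varphi_{3}$ over a field $k$, let $X = X(\varphi_{1}, \varphi_{2}, \varphi_{3})$ be the variety of triples of vectors $(x, y, z)$ with
\[
	\varphi_{1}(x) \varphi_{2}(y) = \varphi_{3}(z) \ne 0.
\]
For a $k$-variety $Z$, let $\odd(Z)$ be the least odd degree of a closed point of $Z$, or $\infty$ if there is no such point.

\begin{MainThm} \label{thm: criterion}
Let $F$ be a field with a valuation $v \colon F^{\times} \to \R$ whose residue field $k$ has characteristic zero. Assume that the value group $\Gamma$ is free with basis $v(t_{1}), v(t_{2}) > 0$. Let
\[
	q = q_{0} \perp t_{1} q_{1} \perp t_{2} q_{2} \perp t_{1} t_{2} q_{3},
\]
where each $q_{i}$ is a diagonal form with unit coefficients whose reduction $\varphi_{i}$ is anisotropic over $k$, and $\varphi_{0} = \form{1}$. Put $G = \Spin(q)$ and $X = X(\varphi_{1}, \varphi_{2}, \varphi_{3})$. Then there is a homomorphism $\varepsilon \colon G(F) \to \{\pm 1\}$ such that:
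\begin{enumerate}
\item \label{ass: lower bound}
$\varepsilon$ is trivial on $R_{d}G(F)$ if $d < 2 \odd(X)$;
\item \label{ass: existence}
$\varepsilon$ is non-trivial on $RG(F)$ if $\odd(X) < \infty$.
\end{enumerate}
\end{MainThm}

For a quadric, the invariant $\odd$ is $1$ or $\infty$ by Springer's theorem. For $X$ it can be finite and arbitrarily large while the dimensions of the forms stay fixed.

\begin{MainThm} \label{thm: odd degrees}
Let $k_{0}$ be a field of characteristic zero, let $r \ge 4$, and let $N > 1$ satisfy $N \equiv 1 \bmod 20$. There are a finitely generated extension $k/k_{0}$ and anisotropic forms $\varphi_{1}, \varphi_{2}, \varphi_{3}$ over $k$, of dimensions $r$, $4$, $12$, such that $X = X(\varphi_{1}, \varphi_{2}, \varphi_{3})$ satisfies $\odd(X_{k'}) = N$ for every purely transcendental extension $k'/k$.
\end{MainThm}

\subsection{Organization}

Theorem \ref{thm: criterion} is proved in Section \ref{sec: curves}. The character $\varepsilon$ is the residue of one matrix entry. Given a curve whose endpoints have different signs, we follow this entry along the Gauss valuations of $F(s)$. At a radius where the sign changes, the curve reduces to a pair of isometries over a rational function field over $k$. These have the same spinor norm, and the divisor of that spinor norm produces a point of odd degree on $X$. The converse uses Knebusch's norm principle.

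Theorem \ref{thm: odd degrees} is proved in Section \ref{sec: odd points}, which is independent of Section \ref{sec: curves}. We take $\varphi_{3}$ to be a subform of $\varphi_{1} \otimes \varphi_{2}$ and use a valuation of $k$ with residue characteristic two. On the residue field, the single equation of $X$ forces $z = x \otimes y$. Hence points of odd degree on $X$ reduce to points of a linear section of a Segre variety, which we choose to be a K3 surface. For this surface we adapt Voisin's argument \cite{Voi25}, which rests on Mumford's use of holomorphic two-forms \cite{Mum68}.

Section \ref{sec: generic form} deduces Theorem \ref{thm: main} and Corollary \ref{cor: consequences}.

\begin{Notation}
Valuations are written additively. The valuation of a vector or a matrix is the minimum of the valuations of its entries. A vector is \emph{primitive} if its valuation is zero. A bar over an integral element denotes its residue.

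Let $q$ be a non-degenerate quadratic form over a field $L$ of characteristic not $2$. By a \emph{value} of $q$ we mean a non-zero value. We write $\tau_{x}$ for the reflection in an anisotropic vector $x$. Every isometry is a product of reflections. Its spinor norm is $\sn(\tau_{x_{1}} \cdots \tau_{x_{m}}) = \prod q(x_{i}) \in L^{\times}/L^{\times 2}$. The image of $\Spin(q)(L)$ in $\SO(q)(L)$ is the kernel of $\sn$.

We use two classical results on a finite extension $L'/L$ of degree $N$. By \emph{Springer's theorem}, an anisotropic form over $L$ stays anisotropic over $L'$ if $N$ is odd \cite[VII, Theorem 2.7]{Lam05}. By \emph{Knebusch's norm principle}, the norm of a value of $q_{L'}$ is a product of $N$ values of $q$ \cite[VII, Theorem 5.1]{Lam05}.
\end{Notation}


\section{Rational curves on spinor groups over valued fields}
\label{sec: curves}

\subsection{Residues of isometries}

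We begin with a standard consequence of Springer's theory of residue forms. We include the proof, since we will apply it to several valuations, not all discrete.

Let $(L, w)$ be a valued field with value group $\Lambda$ and residue field $\ell$ of characteristic not $2$. Consider a form $q = \perp_{i} c_{i} q_{i}$ on $V = \bigoplus_{i} V_{i}$, where $c_{i} \in L^{\times}$. We call this decomposition \emph{separated} if the $w(c_{i})$ are distinct modulo $2\Lambda$ and each $q_{i}$ is a diagonal form with unit coefficients whose reduction $\bar{q}_{i}$ is anisotropic. For an endomorphism $g$ of $V$, let $g_{ij} \colon V_{j} \to V_{i}$ be its blocks.

\begin{Lem} \label{lem: residues}
Assume that the decomposition is separated.
\begin{enumerate}
\item \label{ass: blocks}
The form $q$ is anisotropic. For $g \in \Orth(q)(L)$, the blocks $g_{ii}$ are integral, and $g \mapsto \bar{g}_{ii}$ is a homomorphism $\Orth(q)(L) \to \Orth(\bar{q}_{i})(\ell)$.
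\item \label{ass: spinor norm}
Suppose that $q = q_{0} \perp c q_{1}$, where $q_{1}$ may be zero, and let $g \in \SO(q)(L)$. Then $\det \bar{g}_{00} = \det \bar{g}_{11}$. This common sign is $1$ if and only if $w(\sn g) \in 2\Lambda$. In that case $\sn g$ is represented by a unit whose residue represents $\sn(\bar{g}_{00}) \sn(\bar{g}_{11})$.
\end{enumerate}
\end{Lem}

\begin{proof}
\eqref{ass: blocks}
Since $\bar{q}_{i}$ is anisotropic, we have $w(q_{i}(x_{i})) = 2 w(x_{i})$ for $x_{i} \in V_{i}$. Hence, for $x = (x_{i}) \ne 0$,
\[
	w(q(x)) = \min_{i} \bigl( w(c_{i}) + 2 w(x_{i}) \bigr),
\]
and the minimum is attained for exactly one index. We call it the \emph{leading index} of $x$. In particular $q$ is anisotropic.

Apply the formula to the images under $g$ of the basis vectors of $V_{j}$. We get
\[
	w(c_{i}) + 2 w(g_{ij}) \ge w(c_{j}),
\]
with strict inequality if $i \ne j$. Thus $g_{ii}$ is integral, and $w(g_{ij} g'_{ji}) > 0$ for $i \ne j$ and any two isometries $g, g'$. It follows that $g \mapsto \bar{g}_{ii}$ is multiplicative.

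Let $x$ have leading index $i$, and scale it so that $x_{i}$ is primitive. Then $q(x)/c_{i}$ is a unit with residue $\bar{q}_{i}(\bar{x}_{i})$. Let $B_{j}$ be the symmetric bilinear form with $B_{j}(y, y) = q_{j}(y)$. The $(j, j)$ block of $\tau_{x}$ is
\[
	y \mapsto y - \frac{2 c_{j} B_{j}(x_{j}, y)}{q(x)} \, x_{j}.
\]
It reduces to $\tau_{\bar{x}_{i}}$ if $j = i$ and to the identity otherwise. Reflections generate $\Orth(q)(L)$, so all $\bar{g}_{ii}$ are isometries.

\eqref{ass: spinor norm}
Write $g$ as a product of reflections in vectors scaled as above, of which $n_{i}$ have leading index $i$. Then $n_{0} + n_{1}$ is even and $\det \bar{g}_{ii} = (-1)^{n_{i}}$. The product of the values of $q$ on these vectors is $c^{n_{1}}$ times a unit whose residue represents $\sn(\bar{g}_{00}) \sn(\bar{g}_{11})$. The assertions follow.
\end{proof}

For the rest of this section we use the notation of Theorem \ref{thm: criterion}, and we put $t_{0} = 1$ and $t_{3} = t_{1} t_{2}$. The decomposition $q = \perp_{i=0}^{3} t_{i} q_{i}$ is separated, and its first summand has dimension one. By Lemma \ref{lem: residues}, the formula
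\[
	\varepsilon(g) = \text{the residue of } \pi(g)_{00}
\]
defines a homomorphism $\varepsilon \colon G(F) \to \Orth(\form{1})(k) = \{\pm 1\}$.

\subsection{From curves to points of odd degree}

Assertion \eqref{ass: lower bound} of Theorem \ref{thm: criterion} follows from the next proposition.

\begin{Prop} \label{prop: curve to point}
Let $\gamma$ be a curve in $G$ of degree at most $d$ such that $\varepsilon(\gamma(0)) \ne \varepsilon(\gamma(\infty))$. Then $X$ has a point over an extension of $k$ of odd degree at most $d/2$.
\end{Prop}

We first reduce $\gamma$ at a suitable radius.

\begin{Lem} \label{lem: reduction of a curve}
Under this assumption, there are an ordering $(i, j, l)$ of $\{1, 2, 3\}$ and elements
\[
	g \in \SO(\psi)(k(\xi)), \qquad g' \in \SO(\psi')(k(\xi)),
\]
where $\xi$ is a variable, $\psi = \form{1} \perp \xi \varphi_{i}$ and $\psi' = \varphi_{j} \perp \xi \varphi_{l}$, with the following properties.
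\begin{enumerate}
\item[(a)] We have $\sn g = \sn g'$.
\item[(b)] The entry $g_{00} \in k(\xi)$ takes opposite values $\pm 1$ at $\xi = 0$ and $\xi = \infty$.
\item[(c)] There is a non-zero $B \in k[\xi]$ of degree at most $d/2$ such that $Bg$ has entries in $k[\xi, \xi^{-1}]$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $\rho \in \R$, let $v_{\rho}$ be the Gauss valuation of $F(s)$ given by
\[
	v_{\rho} \Bigl( \sum_{a} c_{a} s^{a} \Bigr) = \min_{a} \bigl( v(c_{a}) + a \rho \bigr).
\]
Let $\Mon \cong \Z^{3}$ be the group of monomials in $t_{1}, t_{2}, s$. It surjects onto the value group $\Gamma_{\rho}$ of $v_{\rho}$. Every $c \in F^{\times}$ is uniquely of the form $u m$, with $u$ a unit and $m$ a monomial in $t_{1}, t_{2}$; put $\ini(c) = \bar{u} m \in k[\Mon]$. For a non-zero polynomial $\sum c_{a} s^{a}$, its initial form $\ini_{\rho} \in k[\Mon]$ is the sum of the $\ini(c_{a}) s^{a}$ over the terms of least valuation. The residue of a quotient of two polynomials of equal valuation is the quotient of their initial forms.

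Write $\pi(\gamma) = M/Q$ with $\deg Q \le d$, and put $h = M_{00}/Q$. If $\rho \notin \Q\Gamma$, then $\Gamma_{\rho} = \Gamma \oplus \Z\rho$ and the residue field is $k$. The decomposition of $q$ is then separated for $v_{\rho}$. By Lemma \ref{lem: residues}, the function $h$ is a $v_{\rho}$-unit with residue $\varepsilon_{\rho} \in \{\pm 1\}$.

For large $\rho$ we have $v_{\rho}(h - h(0)) > 0$, so $\varepsilon_{\rho} = \varepsilon(\gamma(0))$. Likewise $\varepsilon_{\rho} = \varepsilon(\gamma(\infty))$ for large $-\rho$. The initial forms of $M_{00}$ and $Q$ are locally constant in $\rho$ outside a finite subset of $\Q\Gamma$. Hence there is $\rho_{0} \in \Q\Gamma$ such that $\varepsilon_{\rho}$ has opposite signs just above and just below $\rho_{0}$.

The group $\Gamma_{\rho_{0}}$ is free of rank two. The kernel of $\Mon \to \Gamma_{\rho_{0}}$ is therefore a direct summand of rank one. Let $\xi$ be its generator in which the exponent $e$ of $s$ is positive. The residue field of $v_{\rho_{0}}$ is the rational function field $k(\xi)$. Write
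\[
	\ini_{\rho_{0}}(M_{00}) = m' A(\xi), \qquad \ini_{\rho_{0}}(Q) = m B(\xi),
\]
where $m, m' \in \Mon$ and $A, B \in k[\xi]$ have non-zero constant terms. Note that $\deg B \le d/e$.

For $\rho$ just above $\rho_{0}$, the initial forms are $m' A(0)$ and $m B(0)$. For $\rho$ just below $\rho_{0}$, they are the terms of highest degree in $\xi$. In both cases their quotient is $\varepsilon_{\rho}$. Thus $m = m'$ and $\deg A = \deg B$. So $h$ is a $v_{\rho_{0}}$-unit, and its residue $\bar{h} = A/B$ takes opposite values $\pm 1$ at $0$ and $\infty$.

The classes of $t_{0}, \dots, t_{3}$ form a subgroup of order four in $\Mon/\Mon^{2}$. The kernel of $\Mon/\Mon^{2} \to \Gamma_{\rho_{0}}/2\Gamma_{\rho_{0}}$ is $\{1, \xi\}$. If no $t_{i}$ were congruent to $\xi$, then the decomposition of $q$ would be separated for $v_{\rho_{0}}$, and $\bar{h}$ would be a constant $\pm 1$. Hence $t_{i} \equiv \xi \bmod \Mon^{2}$ for some $i \in \{1, 2, 3\}$. In particular $e$ is even, so $\deg B \le d/2$.

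For the two remaining indices we have $t_{l} \equiv t_{j} \xi \bmod \Mon^{2}$ and $v(t_{j}) \notin 2\Gamma_{\rho_{0}}$. After multiplying the coordinates in $V_{i}$ and $V_{l}$ by suitable elements of $\Mon$, the form becomes
\[
	(q_{0} \perp \xi q_{i}) \perp t_{j} (q_{j} \perp \xi q_{l}).
\]
The two residue forms are $\psi$ and $\psi'$. They are anisotropic over $k(\xi)$, by Lemma \ref{lem: residues} for the $\xi$-adic valuation. So this decomposition into two summands is separated for $v_{\rho_{0}}$.

Let $g$ and $g'$ be the residues of the two diagonal blocks of $\pi(\gamma)$. As $\pi(\gamma)$ has trivial spinor norm, Lemma \ref{lem: residues} \eqref{ass: spinor norm} shows that $g$ and $g'$ have determinant one and satisfy (a). The change of coordinates leaves the entry $h$ unchanged, which gives (b). It multiplies each entry of $M/Q$ by an element of $\Mon$. The residue of such a product, when it is integral, is a Laurent polynomial in $\xi$ divided by $B$. This gives (c).
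\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: curve to point}]
Let $f \in k(\xi)^{\times}$ represent $\sn g = \sn g'$. The decomposition $\psi = \form{1} \perp \xi \varphi_{i}$ is separated at both places $\xi = 0$ and $\xi = \infty$. By Lemma \ref{lem: residues} \eqref{ass: spinor norm}, the values of $g_{00}$ at these places are $(-1)^{\ord_{0} f}$ and $(-1)^{\ord_{\infty} f}$. So $\ord_{0} f + \ord_{\infty} f$ is odd by (b). The divisor of $f$ has degree zero. Hence there is a closed point $P \ne 0, \infty$ of $\Proj^{1}_{k}$ such that $\deg P$ and $\ord_{P} f$ are both odd.

We claim that $g$ has a pole at $P$. Over the local ring $\Order_{P}$, the form $\psi$ is diagonal with unit coefficients, and every isometry $\sigma$ of it is a product of reflections in vectors of unit length. Indeed, for the first basis vector $b$ we have
\[
	\psi(\sigma b - b) + \psi(\sigma b + b) = 4 \psi(b).
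\]
So one of the two terms on the left is a unit, one or two such reflections take $\sigma b$ to $b$, and we conclude by induction on the dimension. If $g$ were regular at $P$, then $\ord_{P} f$ would therefore be even. This proves the claim. By (c), it follows that $\deg P \le d/2$.

Let $E$ be the residue field of $P$ and $a \in E^{\times}$ the value of $\xi$. The forms $\form{1} \perp a \varphi_{i}$ and $\varphi_{j} \perp a \varphi_{l}$ are both isotropic over $E$. Otherwise all values of $\psi$, or all values of $\psi'$, would have even order at $P$, and so would $f$.

By Springer's theorem, $\varphi_{1}, \varphi_{2}, \varphi_{3}$ are anisotropic over $E$. Hence, modulo squares, $-a$ is a value of $\varphi_{i}$, and it is also the product of a value of $\varphi_{j}$ and a value of $\varphi_{l}$. So there are vectors $x, y, z$ over $E$ such that $\varphi_{1}(x) \varphi_{2}(y) \varphi_{3}(z)$ is a non-zero square. After rescaling $z$, we obtain a point of $X(E)$.
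\end{proof}

\subsection{From points of odd degree to curves}

\begin{proof}[Proof of Theorem \ref{thm: criterion} \eqref{ass: existence}]
Let $(\bar{x}, \bar{y}, \bar{z}) \in X(E)$, where $E/k$ has odd degree $N$. Lifting the minimal polynomial of a primitive element, we obtain an extension $F'/F$ of degree $N$ to which $v$ extends uniquely, with residue field $E$. Lift the three vectors to integral vectors $x, y, z$ over $F'$. Write $q_{0} = \form{c_{0}}$ and put
\[
	\alpha = q_{1}(x)/c_{0}, \qquad \beta = q_{3}(z)/q_{2}(y).
\]
These are units with the same residue. We have $q = q' \perp t_{2} q''$, where
\[
	q' = q_{0} \perp t_{1} q_{1}, \qquad q'' = q_{2} \perp t_{1} q_{3}.
\]
Over $F'$, the form $q'$ contains a multiple of $\form{1, t_{1}\alpha}$, and $q''$ contains a multiple of $\form{1, t_{1}\beta}$. These binary forms become isomorphic over the \'etale algebra
\[
	A = F'[\delta]/(\delta^{2} - \beta/\alpha).
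\]

Extend $v$ to an algebraic closure of $F'$. Let $\delta_{+}$ and $\delta_{-}$ be the two images of $\delta$ there, with residues $1$ and $-1$. Choose $\nu \ge 1$ with $2\nu \, v(1 - \delta_{+}) > v(t_{1})$. Define
\[
	p(s) = \bigl( s + (1 - \delta)^{\nu} \bigr)^{2} + t_{1} \alpha \in A[s],
	\qquad
	f(s) = N_{A/F}(p(s)) \in F[s].
\]
The two images of $p(0)$ have valuations $v(t_{1})$ and $0$. Both images of $p(t_{1}^{-1})$ have valuation $-2v(t_{1})$. Therefore
\begin{equation} \label{eq: parities}
	v(f(0)) = N v(t_{1}) \notin 2\Gamma,
	\qquad
	v(f(t_{1}^{-1})) = -4N v(t_{1}) \in 2\Gamma.
\end{equation}

Over each field factor of $A \otimes_{F} F(s)$, the element $p$ is a value of $\form{1, t_{1}\alpha}$. So it is a quotient of two values of $q'$, and also a quotient of two values of $q''$. By Knebusch's norm principle, $f$ is, modulo squares, a product of an even number of values of $q'$ over $F(s)$, and the same holds for $q''$. Hence there are elements
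\[
	g' \in \SO(q')(F(s)), \qquad g'' \in \SO(t_{2} q'')(F(s)),
\]
both of spinor norm $f$. Their direct sum has trivial spinor norm and lifts to some $\gamma \in G(F(s))$.

The form $q$ is anisotropic over $F$. Apply Lemma \ref{lem: residues}, with a single summand, to the valuation of $F(s)$ at a rational point $b$. It shows that $\pi(\gamma)$ is regular at $b$. So is $\gamma$, because $\pi$ is finite. The same lemma gives $\sn(g'(b)) = f(b)$ whenever $f$ is a unit at $b$.

Finally, apply Lemma \ref{lem: residues} \eqref{ass: spinor norm} to $q' = q_{0} \perp t_{1} q_{1}$ and $v$. For $b = 0$ and $b = t_{1}^{-1}$, it shows that $\varepsilon(\gamma(b)) = 1$ if and only if $v(f(b)) \in 2\Gamma$. By \eqref{eq: parities}, the element $\gamma(0) \gamma(t_{1}^{-1})^{-1}$ of $RG(F)$ has sign $-1$.
\end{proof}


\section{Points of large odd degree}
\label{sec: odd points}

\subsection{A generic K3 surface in characteristic two}
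\label{sec: K3}

Let $\kappa_{1}$ be any field of characteristic two. Let $\kappa = \kappa_{1}(b)$ be the rational function field in $64$ variables $b_{ijl}$, where $1 \le i, j, l \le 4$. Define $S \subset \Pi = \Proj^{3} \times \Proj^{3}$ over $\kappa$ by
\begin{equation} \label{eq: bilinear equations}
	\sum_{i, j = 1}^{4} b_{ijl} x_{i} y_{j} = 0 \qquad (l = 1, \dots, 4).
\end{equation}
By Bertini's theorem, $S$ is a smooth, geometrically integral surface. Its canonical bundle is trivial by adjunction, and the Koszul resolution gives $H^{1}(S, \Order) = 0$. Thus $S$ is a K3 surface. Let $\omega$ be a generator of $H^{0}(S, \Omega^{2})$. A K3 surface has no non-zero global vector fields, by Rudakov and Shafarevich \cite{RS76}. Hence $H^{0}(S, \Omega^{1}) = 0$. The two hyperplane classes satisfy
\[
	\deg h_{1}^{2} = \deg h_{2}^{2} = 4, \qquad \deg h_{1} h_{2} = 6.
\]

We use the action of Chow correspondences on Hodge cohomology, which is constructed over any perfect field in \cite[\S\S 2--3]{CR11}. What we need is the following. Let $Y$ be a smooth connected projective variety over an algebraic closure $\bar{\kappa}$. Every class $Z \in \CH^{2}(Y \times S_{\bar{\kappa}})$ defines a form $Z^{\ast}\omega \in H^{0}(Y, \Omega^{2})$, additively in $Z$, with these properties.
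\begin{enumerate}
\item[(H1)] If $f \colon Y' \to Y$ is a morphism of such varieties, then $((f \times \id)^{\ast} Z)^{\ast}\omega = f^{\ast}(Z^{\ast}\omega)$.
\item[(H2)] Let $Z$ be an integral subvariety. If it does not dominate $Y$, then $Z^{\ast}\omega = 0$. If it is dominant and generically \'etale over $Y$, then at the generic point $Z^{\ast}\omega$ is the trace of the pullback of $\omega$ to $Z$.
\end{enumerate}
We write $\deg Z$ for the degree of $Z$ over $Y$.

\begin{Lem} \label{lem: correspondences}
Let $Z \in \CH^{2}(S \times S)$ be a class defined over $\kappa$. If $\deg Z$ is odd, then $Z^{\ast}\omega = \omega$.
\end{Lem}

\begin{proof}
Over $\kappa_{1}$, let $I$ be the variety of triples $(b, p, p')$, where $b \in \Aff^{64}$ and $p \ne p'$ are points of $\Pi$ satisfying \eqref{eq: bilinear equations}. Two distinct points impose independent conditions on sections of $\Order(1, 1)$. So $I$ is a vector bundle over $\Pi^{2} \setminus \Delta_{\Pi}$. The generic fiber of $I \to \Aff^{64}$ is $S^{2} \setminus \Delta_{S}$. By localization and homotopy invariance, the restriction maps
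\[
	\CH^{2}(\Pi^{2}) \to \CH^{2}(\Pi^{2} \setminus \Delta_{\Pi})
	\to \CH^{2}(I) \to \CH^{2}(S^{2} \setminus \Delta_{S})
\]
are surjective. Hence $Z = c \Delta_{S} + Z'$, where $c \in \Z$ and $Z'$ is an integral polynomial in the four hyperplane classes.

Geometrically, $Z'$ is a combination of cycles that do not dominate the first factor and of cycles $S \times \{\text{point}\}$. So $Z'^{\ast}\omega = 0$ by (H2). The degree of $Z'$ is an integral combination of $4$ and $6$. Therefore $c$ is odd, and $Z^{\ast}\omega = c\,\omega = \omega$ in characteristic two.
\end{proof}

\subsection{Points over the function field of a symmetric power}

Let $C_{N} \subset S^{N}$ be the open set of tuples of distinct points, and put $Y_{N} = C_{N}/\Sym_{N}$. This is a smooth, geometrically integral variety parametrizing the \'etale subschemes of degree $N$ of $S$. The proof of the next proposition follows the method of \cite{Mum68} and \cite{Voi25}.

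\begin{Prop} \label{prop: no small odd points}
Let $N > 1$ satisfy $N \equiv 1 \bmod 20$. Over the field $\kappa(Y_{N})$, the surface $S$ has no closed point of odd degree less than $N$.
\end{Prop}

\begin{proof}
Let $P$ be a closed point of odd degree $e$. Its residue field is separable over $\kappa(Y_{N})$. Base change $P$ to $\kappa(S^{N})$ and let $Z \subset S^{N} \times S$ be the closure. Then $Z$ is invariant under $\Sym_{N}$ and generically \'etale of degree $e$ over $S^{N}$.

Since $H^{0}(S, \Omega^{1}) = 0$, the K\"unneth formula shows that the forms $\pr_{i}^{\ast}\omega$ are a basis of $H^{0}(S^{N}_{\bar{\kappa}}, \Omega^{2})$. By (H1), the form $Z^{\ast}\omega$ is symmetric. So
\[
	Z^{\ast}\omega = \lambda \sum_{i = 1}^{N} \pr_{i}^{\ast}\omega
\]
for some $\lambda \in \bar{\kappa}$.

We show that $\lambda = 1$. The very ample class $H = h_{1} + h_{2}$ has $\deg H^{2} = 20$, and $\kappa$ is infinite. Intersecting general members of $|H|$ and $|\frac{N - 1}{20} H|$ gives a point $y \in Y_{N - 1}(\kappa)$. The function field of $S \times Y_{N - 1}$ lies between $\kappa(Y_{N})$ and $\kappa(S^{N})$. Base change $P$ to this field and let $Z_{1}$ be the closure in $(S \times Y_{N - 1}) \times S$. The Gysin pullback of $Z_{1}$ along $y$ is a class $Z_{y} \in \CH^{2}(S \times S)$. It is defined over $\kappa$ and has degree $e$.

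The pullback of $Z_{1}$ along the \'etale map $C_{N - 1} \to Y_{N - 1}$ is the restriction of $Z$. Choose $\tilde{y} \in C_{N - 1}(\bar{\kappa})$ above $y$, and let $f \colon S_{\bar{\kappa}} \to S_{\bar{\kappa}}^{N}$ be the map $p \mapsto (p, \tilde{y})$. Over $\bar{\kappa}$ we then have $Z_{y} = (f \times \id)^{\ast} Z$. By Lemma \ref{lem: correspondences} and (H1),
\[
	\omega = Z_{y}^{\ast}\omega = f^{\ast}(Z^{\ast}\omega) = \lambda \omega.
\]

It follows that the alternating form $Z^{\ast}\omega$ has rank $2N$ at the generic point. On the other hand, (H2) expresses it, over a separable closure of $\bar{\kappa}(S^{N})$, as a sum of $e$ pullbacks of $\omega$. Each of these has rank at most two. Hence $e \ge N$.
\end{proof}

\subsection{Quadratic forms in characteristic zero}

Let $k_{0}$, $r$ and $N$ be as in Theorem \ref{thm: odd degrees}. Take independent variables $a_{1}, \dots, a_{r}$, $u_{1}, \dots, u_{4}$ and $b_{ijl}$, and put $K = k_{0}(a, u, b)$. Define
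\[
	\varphi_{1} = \form{a_{1}, \dots, a_{r}}, \qquad \varphi_{2} = \form{u_{1}, \dots, u_{4}}.
\]
Let $\varphi_{3}$ be the restriction of the form $\sum_{i, j = 1}^{4} a_{i} u_{j} z_{ij}^{2}$ to the $12$-dimensional space
\[
	\Theta = \Bigl\{ z \in K^{4 \times 4} \Bigm| \sum_{i, j} b_{ijl} z_{ij} = 0 \text{ for } l = 1, \dots, 4 \Bigr\}.
\]

Extend the $2$-adic valuation of $\Q$ to $k_{0}$, and let $\kappa_{0}$ be the residue field. Give $K$ the Gauss valuation, with valuation ring $\Order$. Its residue field is the field $\kappa$ of Section \ref{sec: K3} for $\kappa_{1} = \kappa_{0}(a, u)$. The equations \eqref{eq: bilinear equations} define a smooth projective $\Order$-scheme $\mathcal{S}$ with geometrically integral fibers, whose special fiber is $S$. Let $\mathcal{Y}_{N}$ be the quotient by $\Sym_{N}$ of the scheme of $N$-tuples of disjoint points of $\mathcal{S}$. It is smooth over $\Order$, with special fiber $Y_{N}$.

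Let $k$ be the function field of $\mathcal{Y}_{N}$. The local ring of $\mathcal{Y}_{N}$ at the generic point of $Y_{N}$ is essentially \'etale over a Gauss valuation ring, so it is a valuation ring. Thus $k$ carries a valuation $w$ with residue field $\ell = \kappa(Y_{N})$.

\begin{Lem} \label{lem: reduction mod 2}
The forms $\varphi_{1}, \varphi_{2}, \varphi_{3}$ are anisotropic over $k$. If $X = X(\varphi_{1}, \varphi_{2}, \varphi_{3})$ has a point over an extension $E/k$ of odd degree $e$, then $S$ has a point over an extension of $\ell$ of odd degree at most $e$.
\end{Lem}

\begin{proof}
Let $E/k$ have odd degree $e$, and let $k^{h}$ be a henselization of $(k, w)$. The \'etale algebra $E \otimes_{k} k^{h}$ has a field factor of odd degree. The residue degree of that factor divides its degree, by Ostrowski's lemma. So $w$ has an extension to $E$ whose residue field $\ell'$ has odd degree at most $e$ over $\ell$.

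The field $\ell'$ is separable over $\kappa_{0}(a, u)$. Hence the $4r$ elements $a_{i} u_{j}$ are linearly independent over the subfield $\ell'^{2}$ of squares. So are the $a_{i}$, and so are the $u_{j}$. It follows that
\[
	w(\varphi_{1}(x)) = 2 w(x), \qquad w(\varphi_{2}(y)) = 2 w(y), \qquad w(\varphi_{3}(z)) = 2 w(z)
\]
for all vectors over $E$, where $w(z) = \min w(z_{ij})$. Taking $E = k$, we see that the three forms are anisotropic.

Now let $(x, y, z) \in X(E)$. By rescaling, we may assume that $x$ and $y$ are primitive. Then $\varphi_{3}(z)$ is a unit, so $z$ is primitive too. Put $z_{ij} = 0$ for $i > 4$. As $\ell'$ has characteristic two, the equation of $X$ reduces to
\[
	\sum_{i = 1}^{r} \sum_{j = 1}^{4} a_{i} u_{j} (\bar{x}_{i} \bar{y}_{j} - \bar{z}_{ij})^{2} = 0.
\]
By linear independence, $\bar{z}_{ij} = \bar{x}_{i} \bar{y}_{j}$ for all $i$ and $j$. In particular $\bar{x}_{i} = 0$ for $i > 4$, so $(\bar{x}, \bar{y})$ defines a point of $\Pi(\ell')$. The equations of $\Theta$ say that this point lies on $S$.
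\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: odd degrees}]
Lemma \ref{lem: reduction mod 2} and Proposition \ref{prop: no small odd points} give $\odd(X) \ge N$.

The generic point of $\mathcal{Y}_{N}$ gives a point $(x, y)$ of $\mathcal{S}$ over an extension $E/k$ of degree $N$. Put $x_{i} = 0$ for $i > 4$ and $z_{ij} = x_{i} y_{j}$. Then $z \in \Theta \otimes_{K} E$ and $\varphi_{1}(x) \varphi_{2}(y) = \varphi_{3}(z)$. This value is non-zero by Springer's theorem. Thus $\odd(X) = N$.

Finally, let $\Sigma$ be any set of new variables. Applied to $k_{0}(\Sigma)$ in place of $k_{0}$, the construction produces the field $k(\Sigma)$ and the same three forms. Hence $\odd(X_{k(\Sigma)}) = N$ as well.
\end{proof}


\section{The generic quadratic form}
\label{sec: generic form}

\subsection{Valuations on rational function fields}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Choose $N > \max(d, 1)$ with $N \equiv 1 \bmod 20$. Apply Theorem \ref{thm: odd degrees} with $r = n - 17$ to get $k$ and $\varphi_{1}, \varphi_{2}, \varphi_{3}$. Diagonalize these forms and put $\varphi_{0} = \form{1}$. The four dimensions add up to $n$.

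By the primitive element theorem, $k$ is the function field of an integral hypersurface in an affine space over $k_{0}$. Let $t_{1}$ be its equation and let $t_{2}$ be one more affine coordinate. We obtain a rational function field $F_{0} = k_{0}(y_{1}, \dots, y_{\mu})$ containing a regular local ring of dimension two with parameters $t_{1}, t_{2}$ and residue field $k$. Let $v$ be the monomial valuation of $F_{0}$ with $v(t_{1}) = 1$ and $v(t_{2}) = \sqrt{2}$. Its residue field is $k$ and its value group is $\Z \oplus \Z\sqrt{2}$.

Lift each $\varphi_{i}$ to a diagonal form $q_{i}$ with unit coefficients over $F_{0}$, and write
\[
	q_{0} \perp t_{1} q_{1} \perp t_{2} q_{2} \perp t_{1} t_{2} q_{3} = \form{c_{1}, \dots, c_{n}}.
\]
Put $m_{0} = n + \mu$ and let $m_{0} \le m \le \infty$. Adjoin $m - \mu$ variables $z_{1}, z_{2}, \dots$ to $F_{0}$, and call the resulting field $F$. Give it the Gauss extension of $v$. The value group is unchanged, and the residue field $k'$ is purely transcendental over $k$. Set
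\[
	x_{i} = c_{i} (1 + t_{1} z_{i}) \qquad (1 \le i \le n).
\]
The field $F$ is freely generated over $k_{0}$ by $x_{1}, \dots, x_{n}$, the $y_{j}$, and the $z_{i}$ with $i > n$. So we may identify it with $k_{0}(x_{1}, \dots, x_{m})$.

Each $x_{i}/c_{i}$ is a unit with residue $1$. Hence $\form{x_{1}, \dots, x_{n}}$ satisfies the assumptions of Theorem \ref{thm: criterion}, with residue forms $(\varphi_{i})_{k'}$. Since $d < N = \odd(X_{k'}) < \infty$, that theorem gives the required homomorphism.
\end{proof}

\subsection{Tori and ultrapowers}

\begin{Lem} \label{lem: tori}
For each $n \ge 21$ there is an integer $d_{0}$ with the following property. For every spinor group $G$ of an $n$-dimensional form over a field $F$ of characteristic zero, and every maximal $F$-torus $T \subset G$, we have $RT(F) \subset R_{d_{0}}G(F)$.
\end{Lem}

\begin{proof}
Let $L$ be the cocharacter lattice of a split maximal torus of $\Spin_{n}$, and let $\Delta$ be the finite automorphism group of the root datum. Fix a permutation $\Delta$-lattice $P$ and a $\Delta$-map $P \to L$ that is surjective on the invariants of every subgroup of $\Delta$.

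The Galois group of $F$ acts on the cocharacters of $T$ through $\Delta$. So $P \to L$ defines a surjection $\Res_{A/F} \Gm \to T$ whose kernel is a flasque torus, where $A$ is an \'etale algebra of degree equal to the rank of $P$. For any such resolution, $RT(F)$ is the image of $A^{\times}$ \cite[Th\'eor\`eme 2]{CTS77}.

An element $a \in A^{\times}$ is joined to $1$ by $(a + s)/(1 + s)$. Over an algebraic closure of $F$, the image of this curve in $\SO_{n}$ is diagonal in a suitable basis. Its entries are Laurent monomials in the functions $(a_{i} + s)/(1 + s)$, where the $a_{i}$ are the conjugates of $a$. The exponents depend only on $P \to L$. Hence the degree of the curve is bounded in terms of $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: consequences}]
\eqref{ass: tori}
Apply Theorem \ref{thm: main} with the integer $d_{0}$ of Lemma \ref{lem: tori}. The resulting homomorphism $\varepsilon$ kills all commutators and all the groups $RT(F)$, but not $RG(F)$.

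\eqref{ass: ultrapower}
For each $d$, choose $g_{d} \in RG(F) \setminus R_{d}G(F)$. Let $g \in G(F^{\ast})$ be the class of this sequence. Suppose that $g \in RG(F^{\ast})$. Multiplying curves together, we find a single curve $\gamma$ over $F^{\ast}$ with $\gamma(0) = g$ and $\gamma(\infty) = 1$. Let it have degree at most $e$. This curve is described by finitely many coefficients subject to finitely many polynomial equations and inequations. By {\L}o\'s's theorem, the set of $d$ for which $g_{d}$ is joined to $1$ by a curve of degree at most $e$ belongs to the ultrafilter. That set is finite, a contradiction.

\eqref{ass: no variety}
Suppose that $Y$ exists. Replacing it by the disjoint union of the members of a finite affine covering, we may assume that it is affine. Lift each $g_{d}$ to $Y(F)$. These lifts define a point of $Y(F^{\ast})$ above $g$. So $g \in RG(F^{\ast})$, contrary to \eqref{ass: ultrapower}.
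\end{proof}

\begin{Rmk}
We do not claim that $21$ is the least possible dimension. The number $m_{0}$ in our construction grows with $d$, so the proof does not decide whether a bound exists over one fixed finitely generated field. The groups considered here are anisotropic. Corollary \ref{cor: consequences} therefore says nothing about the definability of $G(F)^{+}$ for isotropic groups, a question raised in \cite{GHM26}.
\end{Rmk}


\end{document}
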